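\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,array}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\so}{\mathrm{so}}
\newcommand{\sell}{\mathrm{s}\ell}
\newcommand{\IH}{\mathit{IH}}
\newcommand{\IC}{\mathit{IC}}
\newcommand{\IO}{I\Omega}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sHom}{\mathcal{H}\mathit{om}}
\newcommand{\sEnd}{\mathcal{E}\mathit{nd}}
\newcommand{\sExt}{\mathcal{E}\mathit{xt}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Supersymmetry and the Looijenga--Lunts--Verbitsky algebra of
(singular) hyperK\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The cohomology of a compact irreducible hyperK\"ahler manifold is a
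module over $\so(4,b_2-2)$.  We derive this action from the
supersymmetric sigma model, by an argument which survives when the
target becomes singular.  As a result $\so(4,b_2-2)$ acts on the
intersection cohomology of every primitive symplectic variety, whatever
its singularities and its second Betti number.  In the projective case
it also acts on the intersection cohomology of the closure of every
symplectic leaf, and the identity `perverse $=$ Hodge' follows for every
Lagrangian fibration.
\end{abstract}

\section{Introduction}

By the hard Lefschetz theorem, a K\"ahler class turns the cohomology of
a compact manifold into a representation of $\so(2,1)$.  The three
K\"ahler classes of a hyperK\"ahler metric enlarge this to $\so(4,1)$
\cite{V90}.  If the manifold is irreducible, the classes of degree two
together generate $\so(4,b_2-2)$, the algebra of Verbitsky \cite{V95}
and Looijenga--Lunts \cite{LL}.  Developing a suggestion of Witten,
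Figueroa-O'Farrill, K\"ohl and Spence \cite{FKS} identified the first
two algebras with the Lorentz symmetry left over when a four- or
six-dimensional sigma model is reduced to quantum mechanics.  They asked
whether the third also comes from supersymmetry, a question raised again
in \cite{KimSaberi}.

Many of the hyperK\"ahler spaces met as moduli spaces are singular.  The
standard class of compact examples is that of the primitive symplectic
varieties \cite{BL}, whose definition is recalled in Section~3.1.  For
these the Lefschetz theory lives on the intersection cohomology
$\IH^*(X)$.  Felisetti, Shen and Yin \cite{FSY} determined the algebra
when $X$ has a symplectic resolution, by reduction to the smooth case.
Tighe \cite{T1} treated isolated singularities with $b_2\geq5$, using
the density of the monodromy group, and also orbifolds.  Both papers
expect the result to hold in general.

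Our aim is to answer the question of \cite{FKS} and, by the same
argument, to prove this expectation.  Let $X$ be a primitive symplectic
variety, let $b_2=\dim H^2(X,\CC)$, and let $\ip{-}{-}$ be the
Beauville--Bogomolov form.  With no hypothesis on the singularities or
on $b_2$, we will show the following.
\begin{itemize}\itshape
\item[\rm(A)] Cup product $L_x$ with $x\in H^2(X,\CC)$ satisfies the
hard Lefschetz theorem on $\IH^*(X)$ if and only if $\ip{x}{x}\neq0$.
For real such $x$, the operators $L_x$ and their $\sell(2)$ partners
$\Lambda_x$ generate a real Lie algebra isomorphic to $\so(4,b_2-2)$.
\item[\rm(B)] If $X$ is projective, the complexified algebra contains
the operator which acts as $p-q$ on $\IH^{p,q}(X)$.  Moreover the same
algebra acts on $\IH^*(\overline Z,\cL)$, with $L_x$ acting by cup
product, for every symplectic leaf $Z\subset X$ and every local system
$\cL$ on $Z$ with finite monodromy.
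\item[\rm(C)] If $X$ is projective, the perverse filtration $P$ of any
Lagrangian fibration of $X$ obeys
$\dim\mathrm{Gr}^P_p\IH^{p+q}(X)=\dim\IH^{p,q}(X)$.
\end{itemize}
Statement (C) answers the question posed in \cite[\S0.3]{FSY}; the
smooth case is due to Shen and Yin \cite{SY}.

The mechanism is simple.  Stop the dimensional reduction in two
dimensions, where the transverse rotations form an $\so(4)$ R-symmetry.
Each harmonic $(1,1)$-form gives a fermion bilinear which commutes with
a supercharge and is the top component of a vector of $\so(4)$.  These
bilinears are in general not conserved, but they act on the ground
states.  There a single Wick contraction, together with R-symmetry,
fixes all their commutators.  Since neither the metric nor its
deformations enter this calculation, it can be repeated on a singular
space once we know that the fermions extend across the singularities.

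Several ingredients have precedents.  That commutators of chiral ring
matrices in an $N{=}(4,4)$ theory give the curvature of a bundle with
holonomy in $\mathrm{SO}(4)\times\mathrm{SO}(b_2-2)$ was found in
\cite{dBMPV}.  The commutator of a $(1,1)$-class with the Poisson
bivector is used by Schnell \cite{Sch23}, and its place in the algebra
of a smooth variety is known \cite{Taelman}.  The extension of the
fermions rests on a local estimate, \eqref{eq:support} below.  It was
proved by Xin \cite{Xin} in the presence of local symplectic
resolutions, and recently in general by Liang \cite[Appendix B]{Liang},
using the fact that symplectic singularities are conical.  We give a
short proof which does not need that fact.  The estimate by itself
yields the subalgebra $\so(4)$.  What we add is the rest of the algebra.

Section~2 deals with the smooth case: we review the relevant Hodge
theory and then derive the algebra from the sigma model.  Section~3
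deals with the singular case in the same order and proves (A), (B) and
(C).  Section~4 contains some final remarks.

\section{The smooth case}

Throughout this section $X$ is a compact irreducible hyperK\"ahler
manifold of complex dimension $2n$.  We fix a complex structure, with
K\"ahler form $\omega$ and holomorphic symplectic form $\sigma$.

\subsection{Some Hodge theory on hyperK\"ahler manifolds}

The second cohomology decomposes as
\begin{equation}\label{eq:V}
V=H^2(X,\CC)=\CC\sigma\oplus W\oplus\CC\bar\sigma~,\qquad W=H^{1,1}(X)~.
\end{equation}
The Beauville--Bogomolov form is the symmetric bilinear form for which
$\sigma$ and $\bar\sigma$ are null and orthogonal to $W$, and
\begin{equation}\label{eq:BB}
\ip{\sigma}{\bar\sigma}=1~,\qquad
\ip{\alpha}{\beta}=n\,
\frac{\int_X\alpha\beta(\sigma\bar\sigma)^{n-1}}
{\int_X(\sigma\bar\sigma)^n}\qquad(\alpha,\beta\in W)~.
\end{equation}
It is real, of signature $(3,b_2-3)$ \cite{B83}.  We adjoin two real
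null vectors $u,v$, orthogonal to $V$ and with $\ip{u}{v}=-1$.  The
resulting space $\widehat V$ has signature $(4,b_2-2)$.  We identify
$\so(\widehat V)$ with $\bigwedge^2\widehat V$ by
\begin{equation*}
(x\wedge y)\,z=\ip{y}{z}\,x-\ip{x}{z}\,y~.
\end{equation*}

We will use the splitting $\widehat V=E\oplus W$, where $E$ is spanned
by $u,\sigma,\bar\sigma,v$.  The algebra $\so(E)$ is the sum of two
commuting copies of $\sell(2)$, with raising and lowering operators
\begin{equation}\label{eq:soE}
(u\wedge\sigma,\ v\wedge\bar\sigma)\qquad\text{and}\qquad
(u\wedge\bar\sigma,\ v\wedge\sigma)~.
\end{equation}
The two Cartan generators have sum $-2\,u\wedge v$ and difference
$2\,\sigma\wedge\bar\sigma$.  As a representation $E$ is the
$(\mathbf2,\mathbf2)$, with highest weight vector $u$.

\subsection{Chiral operators in the sigma model}

The states of the six-dimensional sigma model reduced to one dimension
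are the differential forms on $X$.  The hamiltonian is the laplacian,
and one of the supercharges is $Q=\bar\partial$ \cite{FKS}.  Let
$\psi^a$ and $\bar\psi^{\bar a}$ be the fermions which create $dz^a$ and
$d\bar z^{\bar a}$, and let $\psi_a$ be the annihilator with
$[\psi_a,\psi^b]_+=\delta_a^b$.  With
$\sigma^{ab}\sigma_{bc}=\delta^a_c$, put
\begin{equation}\label{eq:ef}
e=\tfrac12\sigma_{ab}\psi^a\psi^b~,\qquad
f=\tfrac12\sigma^{ab}\psi_a\psi_b~,\qquad h=[e,f]~.
\end{equation}
Then $h=p-n$ on forms of type $(p,q)$, so that $(e,h,f)$ is an
$\sell(2)$ triple.  It commutes with $Q$ because $\sigma$ is
holomorphic.  We write $(\bar e,\bar h,\bar f)$ for the conjugate
triple.

These operators are Lorentz generators.  Indeed, among the conserved
charges $J_{mn}$, $1\leq m,n\leq5$, of \cite{FKS}, the pair
$J_{i4},J_{i5}$ spans the exterior product with the $i$th K\"ahler form
and its adjoint.  Take $\omega$ to be the first K\"ahler form, so that
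$\sigma$ and $\bar\sigma$ span the other two.  Our two triples then span
the complexified $\so(4)$ of the $J_{mn}$ with $m,n\geq2$.  This is the
R-symmetry of the model in the $(x^0,x^1)$ plane.

To a harmonic $(1,1)$-form $\alpha$ we associate the bilinear
$\hat\alpha=\alpha_{a\bar b}\psi^a\bar\psi^{\bar b}$.  It commutes with
$e$ and $\bar e$ and has weight $(1,1)$, so it is the top component of a
vector of $\so(4)$.  For $\alpha=\omega$ this vector consists of the
four remaining Lorentz generators $J_{1m}$.  If $\alpha$ is not a
multiple of $\omega$, then $\hat\alpha$ is not conserved: its commutator
with the laplacian has leading term $-2(\nabla^i\hat\alpha)\nabla_i$,
and $\alpha$ is not parallel.

However $\hat\alpha$ does commute with $Q$.  The ground states represent
the cohomology of $Q$.  Hence, if $\Pi$ projects onto them, the map
$A\mapsto\Pi A\Pi$ is multiplicative on operators commuting with $Q$,
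and it kills those of the form $[Q,B]_+$.  In particular
$\Pi\hat\alpha\Pi$ is the cup product $L_\alpha$, and all the $L_x$,
$x\in V$, commute.

We need one more relation.  From \eqref{eq:ef} we have
$[f,\hat\alpha]=\sigma^{ac}\alpha_{c\bar b}\psi_a\bar\psi^{\bar b}$, and
one further contraction gives
\begin{equation*}
[[f,\hat\alpha],\hat\beta]=
\sigma^{ca}\alpha_{c\bar b}\beta_{a\bar d}\,
\bar\psi^{\bar b}\bar\psi^{\bar d}~.
\end{equation*}
The right-hand side is exterior product with a $(0,2)$-form.  This form
is $\bar\partial$-closed, because the left-hand side commutes with $Q$.
Since $H^{0,2}(X)=\CC\bar\sigma$, the operator equals
$\kappa(\alpha,\beta)\,\bar e+[Q,B]_+$ for some number
$\kappa(\alpha,\beta)$ and some $B$.

To find $\kappa$, act on the class $1\in H^0(X)$.  As $f$ kills $1$,
$\alpha$ and $\beta$, we obtain
$f(\alpha\beta)=\kappa(\alpha,\beta)\bar\sigma$.  Now apply $e^n$, using
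$[e^n,f]=ne^{n-1}(h+n-1)$ and $e^n(\alpha\beta)=0$.  The result is
\begin{equation}\label{eq:kappa}
n\,\sigma^{n-1}\alpha\beta=\kappa(\alpha,\beta)\,\sigma^n\bar\sigma~.
\end{equation}
Multiplying by $\bar\sigma^{n-1}$ and integrating, we recognise
\eqref{eq:BB}.  On the ground states, therefore,
\begin{equation}\label{eq:wick}
[[f,L_\alpha],L_\beta]=\ip{\alpha}{\beta}\,L_{\bar\sigma}
\qquad(\alpha,\beta\in W)~.
\end{equation}

\subsection{Closure of the algebra}

Nothing else about the sigma model is needed.  With a view to Section~3
we list exactly what will be used.  We have a space $V$ as in
\eqref{eq:V}, with a real form $\ip{-}{-}$ as in Section~2.1.  We also
have a finite-dimensional space $M=\bigoplus M^{p,q}$ with
$M^{0,0}\neq0$, a complex conjugation exchanging $M^{p,q}$ and
$M^{q,p}$, and an integer $m\geq1$, such that:
\begin{itemize}
\item[(H1)] $V$ acts linearly on $M$ by commuting operators $L_x$,
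compatibly with bidegrees and with conjugation;
\item[(H2)] $e=L_\sigma$ and $h=p-m$ belong to an $\sell(2)$ triple
$(e,h,f)$ with $f$ of bidegree $(-2,0)$;
\item[(H3)] the relation \eqref{eq:wick} holds.
\end{itemize}
\emph{Under these hypotheses there is a faithful representation $\rho$
of $\so(\widehat V)$ on $M$ with}
\begin{equation}\label{eq:rho}
\rho(u\wedge x)=L_x\quad(x\in V)~,\qquad
\rho(-2\,u\wedge v)=p+q-2m~,\qquad
\rho(2\,\sigma\wedge\bar\sigma)=p-q~.
\end{equation}

We construct $\rho$ on each of the three summands of
$\so(\widehat V)=\bigwedge^2E\oplus(E\wedge W)\oplus\bigwedge^2W$.

In a finite-dimensional $\sell(2)$-module, such as $\End M$, a highest
weight vector of weight zero is invariant.  Thus $\bar e$, which
commutes with $e$ and $h$, commutes with $f$.  Then $f$ commutes with
$\bar e$ and $\bar h$, and hence with $\bar f$.  By conjugation and by
the bidegrees, the remaining mixed brackets vanish as well.  Sending the
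pairs \eqref{eq:soE} to $(e,f)$ and $(\bar e,\bar f)$ therefore defines
a representation $\rho$ of $\so(E)$.

For $\alpha\in W$, the operator $L_\alpha$ is a highest weight vector of
weight $(1,1)$ in $\End M$.  So there is a unique $\so(E)$-equivariant
map $E\to\End M$ sending $u$ to $L_\alpha$.  We denote it by
$\xi\mapsto\rho(\xi\wedge\alpha)$.  It is linear in $\alpha$, and
\eqref{eq:rho} now holds.

Next fix $\alpha,\beta\in W$ and consider the equivariant map
\begin{equation*}
\xi\otimes\eta\longmapsto
[\rho(\xi\wedge\alpha),\rho(\eta\wedge\beta)]
+\ip{\alpha}{\beta}\,\rho(\xi\wedge\eta)
\end{equation*}
on $E\otimes E=(\mathbf3,\mathbf3)\oplus(\mathbf1,\mathbf3)\oplus
(\mathbf3,\mathbf1)\oplus(\mathbf1,\mathbf1)$.  It kills $u\otimes u$ by
(H1).  Since $(v\wedge\bar\sigma)u=\bar\sigma$, we have
$\rho(\bar\sigma\wedge\alpha)=[f,L_\alpha]$, so it kills
$\bar\sigma\otimes u$ by (H3).  It kills $\sigma\otimes u$ by the
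conjugate of (H3), the form being real.  These three tensors generate
the first three summands.  The map therefore factors through the inner
product on $E$, and we may define $\rho(\alpha\wedge\beta)$ by
\begin{equation}\label{eq:closure}
[\rho(\xi\wedge\alpha),\rho(\eta\wedge\beta)]=
-\ip{\alpha}{\beta}\,\rho(\xi\wedge\eta)
-\ip{\xi}{\eta}\,\rho(\alpha\wedge\beta)~.
\end{equation}
This operator commutes with $\so(E)$ and is bilinear and antisymmetric
in $\alpha,\beta$.  Equation \eqref{eq:closure} is the bracket of
$\so(\widehat V)$.

Given $\eta\in E$, choose $\xi\in E$ with $\ip{\xi}{\xi}=1$ and
$\ip{\xi}{\eta}=0$.  Then
$\rho(\alpha\wedge\beta)=-[\rho(\xi\wedge\alpha),\rho(\xi\wedge\beta)]$
and $(\xi\wedge\eta)\xi=-\eta$.  For $\gamma\in W$, the Jacobi identity
and \eqref{eq:closure} give
\begin{align*}
[\rho(\alpha\wedge\beta),\rho(\eta\wedge\gamma)]
&=\ip{\alpha}{\gamma}\,[\rho(\xi\wedge\eta),\rho(\xi\wedge\beta)]
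-\ip{\beta}{\gamma}\,[\rho(\xi\wedge\eta),\rho(\xi\wedge\alpha)]\\
&=\ip{\beta}{\gamma}\,\rho(\eta\wedge\alpha)
-\ip{\alpha}{\gamma}\,\rho(\eta\wedge\beta)~,
\end{align*}
which is again the bracket of $\so(\widehat V)$.  The elements $A$ such
that $[\rho(A),\rho(B)]=\rho([A,B])$ for all $B$ form a subalgebra.  We
have shown that it contains $\bigwedge^2E$ and $E\wedge W$, and these
generate.  Hence $\rho$ is a representation.  It is faithful because
$h\neq0$ and $\so(\widehat V)$ is simple, $\widehat V$ having dimension
at least five.

It remains to compare $\rho$ with the Lefschetz theory.  If $x\in V$ is
not null, then $[u\wedge x,v\wedge x]=-\ip{x}{x}\,u\wedge v$ shows that
\begin{equation}\label{eq:Lambda}
\Lambda_x=\frac{2}{\ip{x}{x}}\,\rho(v\wedge x)
\end{equation}
completes $L_x$ and $p+q-2m$ to an $\sell(2)$ triple.  This is the hard
Lefschetz theorem for $x$.  If $x\neq0$ is null, it lies in the
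$\mathrm{SO}(V)$-orbit of $\sigma$.  The group $\mathrm{Spin}(V)$ acts
on $M$ preserving the total degree, and it conjugates $L_x$ into
$L_\sigma$.  Then $L_x^{m+1}=0$, so $L_x^{2m}$ kills $M^{0,0}$ and hard
Lefschetz fails.  Finally, the elements $u\wedge x$ and $v\wedge x$ with
$x$ real and not null generate $\bigwedge^2\widehat V_\RR$.  Thus the
corresponding $L_x$ and $\Lambda_x$ generate $\so(4,b_2-2)$.

For $M=H^*(X)$ this answers the question of \cite{FKS}.  Since $\Pi$
commutes with the R-symmetry, every $\rho(\xi\wedge\alpha)$ is the
ground-state matrix of a fermion bilinear.  The algebra $\so(4,b_2-2)$
is generated, after complexification, by the R-symmetry multiplets of
the chiral bilinears, and $\so(4,1)$ is the part which comes from the
one conserved multiplet.

\section{The singular case}

We now let $X$ be singular and take $\IH^*(X)$ as the space of ground
states.  After recalling the results we need, we extend the fermions
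across the singularities and then verify (H1)--(H3).  Sheaves are taken
in the analytic topology.

\subsection{Symplectic varieties and Saito's construction}

A \emph{symplectic variety} is a normal variety with a holomorphic
symplectic form $\sigma$ on its smooth locus which extends
holomorphically to a resolution.  Its singularities are rational and
Gorenstein, and its dualising sheaf is trivial \cite{B00}.  By normality
the Poisson bracket is defined on the whole structure sheaf.

The variety $X$ is \emph{primitive} if it is compact K\"ahler,
$H^1(X,\cO_X)=0$ and $H^0(X_\reg,\Omega^2)=\CC\sigma$.  In that case
$H^2(X,\CC)$ is a Hodge substructure of the cohomology of a resolution.
It has the form \eqref{eq:V}, and the map to $H^2(X,\cO_X)$ is the
projection onto $\CC\bar\sigma$.  The form \eqref{eq:BB} again has
signature $(3,b_2-3)$, and $\int_Xx^{2n}$ is a fixed nonzero multiple of
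$\ip{x}{x}^n$ \cite{BL,Schwald}.

An algebraic symplectic variety is stratified by finitely many connected
symplectic manifolds, its \emph{leaves}.  Near a point of a leaf $Z$ it
is isomorphic to a product
\begin{equation}\label{eq:product}
D\times S~,\qquad\sigma=\sigma_D+\sigma_S~,
\end{equation}
where $D$ is a polydisc, $(S,s)$ is a germ of a symplectic variety, and
$Z$ corresponds to $D\times\{s\}$.  This is Kaledin's theorem
\cite[Theorem 2.3]{Kaledin}, in the analytic form of
\cite[Appendix A]{KaplanSchedler}.  We will also use that, between
spaces with rational singularities, holomorphic forms on the smooth
locus can be pulled back along arbitrary holomorphic maps.  This
pull-back extends the usual one and respects composition
\cite[Theorem 1.11]{KS}.

Now let $Y$ be a symplectic variety of dimension $d>0$, either
projective or a small analytic neighbourhood.  Let
$\pi:\widetilde Y\to Y$ be a projective resolution which is an
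isomorphism over $Y_\reg$.  We normalise the intersection complex
$\IC_Y$ to be $\CC$ in degree zero on $Y_\reg$.  Saito \cite{S88,S90}
represents it by a filtered de~Rham complex with graded pieces
$\IO^p[-p]$.  Each $\IO^p$ is a bounded complex of $\cO_Y$-modules with
coherent cohomology.  It restricts to $\Omega^p$ on $Y_\reg$ and
vanishes unless $0\leq p\leq d$.  The following properties are standard
(see also \cite[\S\S4, 8]{KS}).
\begin{itemize}
\item[(S1)] $\IC_Y$ is a direct summand of $R\pi_*\CC$ as a complex of
Hodge modules.  Hence $\IO^p$ is a direct summand of
$R\pi_*\Omega^p_{\widetilde Y}$.  We write $\iota$ for the inclusions
and $r$ for the projections.
\item[(S2)] $R\sHom(\IO^p,\cO_Y)\cong\IO^{d-p}$.
\item[(S3)] $\cH^q(\IO^p)=0$ if $q<0$ or $p+q>d$.  There is a spectral
sequence $E_1^{p,q}=\cH^q(\IO^p)\Rightarrow\cH^{p+q}(\IC_Y)$, and
$\cH^d(\IC_Y)=0$.
\item[(S4)] For a polydisc $D$ one has
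$\IO^p_{D\times Y}\cong\bigoplus_k\Omega_D^k\boxtimes\IO_Y^{p-k}$.
\item[(S5)] If $Y$ is projective, $\IH^k(Y)$ is a pure Hodge structure
of weight $k$, and $\IH^{p,q}(Y)\cong H^q(Y,\IO^p)$, compatibly with
$\iota$ and $r$.
\end{itemize}

\subsection{Fermions at the singularities}

Put $K=\bigoplus_p\IO^p$, let $j:Y_\reg\to Y$ be the inclusion, and let
\begin{equation*}
\cC=j_*\sEnd\Bigl(\bigoplus_p\Omega^p_{Y_\reg}\Bigr)~.
\end{equation*}
This is the sheaf of holomorphic operators built from $\psi^a$ and
$\psi_a$ on the smooth locus, with no condition at the singularities.
We want it to act on $K$.  The relevant estimate \cite{Xin,Liang} is
\begin{equation}\label{eq:support}
\operatorname{codim}\operatorname{Supp}\cH^q(K)\geq2q+2
\qquad\text{for all $q>0$.}
\end{equation}
\emph{Wherever \eqref{eq:support} holds, restriction to the smooth locus
gives}
\begin{equation}\label{eq:extension}
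\cH^0R\sHom(K,K)\cong\cC~,\qquad
\cH^kR\sHom(K,K)=0\quad\text{for $k<0$.}
\end{equation}
This is a form of the uniqueness of coherent intersection complexes
\cite{AB,Sch15,Xin}.

To see it, use (S2) to write $R\sHom(K,K)\cong R\sHom(T,\cO_Y)$ with
$T=K\otimes^LK$.  For $k>0$, the support of $\cH^k(T)$ lies in the union
of the supports of the $\cH^q(K)$ with $2q\geq k$.  For $k<0$ it lies in
the singular locus.  In both cases its codimension is at least $k+2$.
As $Y$ is Cohen--Macaulay, $\sExt^i(\cH^k(T),\cO_Y)$ vanishes for
$k\neq0$ and $i-k\leq1$.  The hyper-Ext spectral sequence now shows that
$R\sHom(T,\cO_Y)$ has no negative cohomology and that its $\cH^0$ is
$\sHom(\cH^0(T),\cO_Y)$.  By normality this sheaf equals $j_*$ of its
restriction to $Y_\reg$, which proves \eqref{eq:extension}.  In
particular a morphism $\IO^p\to\IO^{p'}$ which is invertible on the
smooth locus is invertible, because its inverse extends uniquely.

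We now prove \eqref{eq:support} for every projective symplectic variety,
by descending induction on the dimension of the leaves.  It is trivial
on the open leaf.  Near a point of a leaf of codimension $2c>0$, take a
chart \eqref{eq:product} which otherwise meets only larger leaves.  By
induction and (S4), the estimate holds on $S\setminus\{s\}$.  By (S4)
again, it is enough to show that the stalks
\begin{equation*}
N^{p,q}=\cH^q(\IO_S^p)_s
\end{equation*}
vanish for $q\geq c$.  For $p+q>2c$ they vanish by (S3).

We next show that $N^{p,q}=0$ whenever $p+q<2c$ and $q>p$.  (For
isolated singularities compare \cite{T2}.)  Here $p<c$.  Multiplying by
$\sigma_S^{c-p}$ on a resolution and composing with $\iota$ and $r$
gives a morphism $\IO_S^p\to\IO_S^{2c-p}$.  It is invertible on the
smooth locus, hence on $S\setminus\{s\}$, so its cone is supported at
$s$.  The kernel of $N^{p,q}\to N^{2c-p,q}$ is therefore contained in
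the image of the local cohomology
$H^q_{\mathfrak m}\bigl((\IO_S^p)_s\bigr)$, where $\mathfrak m$ is the
maximal ideal of $\cO_{S,s}$.  By local duality and (S2), this local
cohomology is the Matlis dual of $N^{2c-p,2c-q}$.  The latter vanishes
by (S3) because $p+q<2c$.  The target $N^{2c-p,q}$ vanishes by (S3)
because $q>p$.  Hence $N^{p,q}=0$.  This covers all $q\geq c$ with
$p+q<2c$.

There remains the case $p+q=2c$ with $q\geq c$.  In the spectral
sequence of (S3), the differentials leaving $N^{p,q}$ land in total
degree $2c+1$ and so vanish.  Those arriving come from subquotients of
$N^{p-k,q+k-1}$ with $k\geq1$, and these vanish by the previous
paragraph.  Thus $N^{p,q}$ is a subquotient of $\cH^{2c}(\IC_S)_s=0$.
This completes the proof of \eqref{eq:support}.

By \eqref{eq:extension} there is a canonical morphism
$\cC\to R\sHom(K,K)$.  It is multiplicative, because
$\cC\otimes^L\cC$ lives in degrees $\leq0$ and the target in degrees
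$\geq0$, so that a morphism between them is determined by its effect on
$\cH^0$.  For projective $Y$ we take cohomology, use (S5), and obtain a
homomorphism of algebras
\begin{equation}\label{eq:mu}
\mu:H^*(Y,\cC)\longrightarrow\End\IH^*(Y)~.
\end{equation}
This replaces the map $A\mapsto\Pi A\Pi$ of Section~2.2.

\subsection{The action on intersection cohomology}

Let $X$ be a projective primitive symplectic variety.  We treat $X$ and
its leaves together.  Let $Z$ be a leaf of dimension $2m>0$, let $Y$ be
the normalisation of $\overline Z$ in a connected finite \'etale Galois
cover of $Z$, and let $\varphi:Y\to X$ be the resulting finite map.  The
trivial cover of the open leaf gives $Y=X$.

The form $\sigma$ pulls back to a holomorphic form $\sigma_Y$ on
$\widetilde Y$.  By \eqref{eq:product} and functoriality, over $Z$ this
is the pull-back of the symplectic form of the leaf.  The complement of
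$Z$ in $\overline Z$ has codimension at least two, since leaves have
even dimension.  Hence $(Y,\sigma_Y)$ is a symplectic variety and
$\varphi$ preserves Poisson brackets.  The cohomology class of
$\sigma_Y$ is the pull-back of that of $\sigma$.  Indeed, the two agree
on any smooth projective variety which maps onto $\widetilde Y$ and
whose map to $X$ lifts to a resolution of $X$, and pull-back to such a
variety is injective on cohomology.

We take $M=\IH^*(Y)$, with $L_x$ the cup product by $\varphi^*x$ for
$x\in V=H^2(X,\CC)$.  Since $\iota$ and $r$ come from morphisms of
complexes of sheaves on $Y$, they commute with cup products, and
\begin{equation}\label{eq:sandwich}
L_x=r\circ(\pi^*\varphi^*x\,\cup\,\cdot\,)\circ\iota~.
\end{equation}
They are also morphisms of Hodge structures, so (H1) holds.

We first express $L_x$ through $\mu$.  If $x$ has type $(k,l)$, the
Dolbeault class of $\pi^*\varphi^*x$ comes from a class
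$x_0\in H^l(Y,\pi_*\Omega^k_{\widetilde Y})$.  For $x=\sigma$ we take
$x_0=\sigma_Y$.  For $x=\bar\sigma$ we take the pull-back of its image
in $H^2(X,\cO_X)$.  A class $\alpha\in W$ maps to zero in
$H^2(X,\cO_X)$, and $H^1(X,\cO_X)=0$, so $\alpha$ lifts uniquely to
$H^1(X,\cO_X/\CC)$.  We represent the lift by a \v Cech cocycle of
functions $a_{ij}$ modulo constants, and take
$\alpha_0=[\,d\varphi^*a_{ij}\,]$.

Exterior product on $\widetilde Y$, composed with $\iota$ and $r$,
defines a morphism $\pi_*\Omega^k_{\widetilde Y}\to R\sHom(K,K)$.  By
\eqref{eq:sandwich} it carries $x_0$ to the operator $L_x$.  By
\eqref{eq:extension} it factors through $\cC$ and is determined on the
smooth locus, where it is exterior multiplication.  Therefore
\begin{equation}\label{eq:Lmu}
L_x=\mu(x_0\wedge\,\cdot\,)~.
\end{equation}
For $x\in W$ this is understood up to the usual sign $\pm(-1)^p$ between
the \v Cech and Dolbeault products.  That sign affects the double
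commutator below only through an overall sign independent of $Y$.

The operators \eqref{eq:ef} built from $\sigma_Y$ are global sections of
$\cC$.  Their images under $\mu$ form an $\sell(2)$ triple, and
$\mu(e)=L_\sigma$ by \eqref{eq:Lmu}.  This is (H2).

For (H3), write $\psi(\theta)$ for exterior product with a one-form
$\theta$.  If $a$ and $b$ are local functions on $Y$, then
$[f,\psi(da)]$ is contraction with the hamiltonian vector field of $a$.
With the corresponding sign convention for the Poisson bracket,
\begin{equation}\label{eq:poisson}
\bigl[\,[f,\psi(da)],\,\psi(db)\,\bigr]_+=\{a,b\}~.
\end{equation}
This holds in $\cC$ because it holds on $Y_\reg$.  Let
$\alpha,\beta\in W$ be represented by $a_{ij}$ and $b_{ij}$, and
consider the $\cC$-valued cocycles
\begin{equation*}
A_{ij}=[f,\psi(d\varphi^*a_{ij})]~,\qquad
B_{ij}=\psi(d\varphi^*b_{ij})~.
\end{equation*}
Under $\mu$ they give $[f,L_\alpha]$ and $L_\beta$.  By graded
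commutativity of the cup product, the cocycle $B_{ij}A_{jk}$ is
cohomologous to $-B_{jk}A_{ij}$.  Using \eqref{eq:poisson} and the fact
that $\varphi$ is Poisson, we find in $H^2(Y,\cC)$
\begin{equation*}
A\cup B-B\cup A=[\,A_{ij}B_{jk}+B_{jk}A_{ij}\,]
=\varphi^*[\,\{a_{ij},b_{jk}\}\,]~.
\end{equation*}
The class $[\{a_{ij},b_{jk}\}]$ lies in $H^2(X,\cO_X)=\CC\bar\sigma$.
Applying $\mu$ and using \eqref{eq:Lmu} once more gives
\begin{equation*}
[[f,L_\alpha],L_\beta]=\kappa(\alpha,\beta)\,L_{\bar\sigma}~,
\end{equation*}
where the number $\kappa(\alpha,\beta)$ is the same for every $Y$.  We
may compute it for $Y=X$ by acting on $1\in\IH^0(X)$.  The derivation of
\eqref{eq:kappa} used only the $\sell(2)$ relations and the bidegrees,
so it applies here and gives $\kappa(\alpha,\beta)=\ip{\alpha}{\beta}$.
This is (H3).

All the conclusions of Section~2.3 therefore hold for $\IH^*(Y)$.  For
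$Y=X$ they give (A) in the projective case and, by \eqref{eq:rho}, the
first part of (B).

For the second part of (B), choose the cover of $Z$ so as to trivialise
$\cL$.  Then $\cL$ comes from a representation $R$ of the Galois group
$G$, and $\IH^*(\overline Z,\cL)=(\IH^*(Y)\otimes R)^G$ because
$\varphi$ is finite.  The group $G$ commutes with the grading and with
each $L_x$.  It therefore commutes with the uniquely determined
$\Lambda_x$, and so with the whole algebra, which consequently acts on
the invariants.  For a leaf of dimension zero we take the trivial
action.

Finally let $X$ be primitive but not projective.  It has arbitrarily
small locally trivial deformations which are projective and primitive
\cite{BL}, and these are homeomorphic to $X$
\cite[Proposition 5.1]{AV}.  The $H^*(X)$-module $\IH^*(X)$ is a
topological invariant.  So is the condition $\ip{x}{x}\neq0$, which is
equivalent to $x^{2n}\neq0$.  Hence (A) holds for $X$ as well.
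Table~\ref{tab:dict} collects the correspondences we have used.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|}
\hline
Sigma model & Symplectic variety & Lie algebra\\
\hline\hline
ground states & $\IH^*(X)$ & the module $M$\\
fermions $\psi^a,\psi_a$ & the sheaf $\cC$ & \\
$A\mapsto\Pi A\Pi$ & the homomorphism $\mu$ & \\
R-symmetry & $\sigma$, $\sigma^{-1}$ and conjugates & $\bigwedge^2E$\\
chiral multiplets & $H^{1,1}(X)$ & $E\wedge W$\\
Wick contraction & $[\{a_{ij},b_{jk}\}]\in H^2(X,\cO_X)$ &
$\ip{\alpha}{\beta}$\\
\hline
\end{tabular}
\caption{The sigma model and singular hyperK\"ahler
geometry.\label{tab:dict}}
\end{table}

\subsection{Some consequences}

We deduce (C) by the method of \cite{SY,FSY}.  Let $X$ be projective
with a Lagrangian fibration, and let $\ell\in V$ be the pull-back of an
ample class on the base.  The perverse filtration, indexed from $0$ to
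$2n$, is determined by $L_\ell$ (\cite[Proposition 5.2.4]{dCM}; see
\cite[\S1.2]{FSY}):
\begin{equation}\label{eq:perverse}
P_k\IH^d(X)=\sum_{i\geq1}\ker L_\ell^{\,n+k+i-d}\cap
\operatorname{im}L_\ell^{\,i-1}\cap\IH^d(X)~.
\end{equation}
The base has dimension $n$, so $\ell\neq0$ and $\ell^{2n}=0$.  Thus
$\ell$ is a nonzero null vector.  An element of $\mathrm{Spin}(V)$ then
conjugates $L_\ell$ into $\bar e=L_{\bar\sigma}$ while preserving
degrees, so we may compute dimensions with $\bar e$.  In an irreducible
$\sell(2)$-module, a vector of weight $w$ lies in
$\ker\bar e^{\,t+i}\cap\operatorname{im}\bar e^{\,i-1}$ for some
$i\geq1$ exactly when $t+w\geq0$.  Here $t=n+k-d$ and $w=q-n$, so the
condition is $p\leq k$.  The filtration \eqref{eq:perverse} is therefore
carried to $\bigoplus_{p\leq k}\IH^{p,d-p}(X)$, which proves (C).  (For
irreducible symplectic varieties with $b_2\geq5$, one could also reach
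(C) by combining \cite{Xin,Liang} with the monodromy argument of
\cite{FSY}.)

The action also constrains the Betti numbers: \emph{for odd $k$, the
dimension of $\IH^k(X)$ is divisible by $2^{\lfloor(b_2-1)/2\rfloor}$.}
We may assume that $X$ is projective.  By \eqref{eq:rho} the standard
Cartan generator $\sigma\wedge\bar\sigma$ of $\so(V)$ has half-odd
eigenvalues on $\IH^k(X)$.  All the weights are thus spinorial, and none
has a vanishing coordinate.  The sign changes in the Weyl group
therefore permute them freely, and there are
$2^{\lfloor(b_2-1)/2\rfloor}$ such sign changes.

As an example, take the moduli space of semistable sheaves on a K3
surface, for a generic polarisation and a Mukai vector $kw$ with $w$
primitive, $k\geq2$, $w^2\geq2$ and $(k,w^2)\neq(2,2)$.  It has
non-isolated singularities and no symplectic resolution \cite{KLS}.  It
is primitive with $b_2=23$ \cite{PR}.  Hence $\so(4,21)$ acts on its
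intersection cohomology and on that of the closure of each of its
leaves.

\section{Conclusions}

We have traced the algebra $\so(4,b_2-2)$ to three features of the sigma
model: the R-symmetry, the commutativity of the chiral ring, and the
uniqueness of the chiral operator of charge $(0,2)$.  None of these
requires the generators to be conserved or the target to be smooth.
This is why the algebra acts on the ground states without being a
Lorentz symmetry, and why it persists for arbitrary symplectic
singularities.

One cannot in general enlarge the algebra by replacing $H^2(X)$ with
$\IH^2(X)$.  Let $X$ be obtained by contracting a plane in a projective
fourfold of $\mathrm{K3}^{[2]}$ type.  The decomposition theorem removes
one class of degree four, so $\dim\IH^2(X)=23$ and $\dim\IH^*(X)=323$.
But a representation of $\so(25,\CC)$ in which the lowest eigenvalue of
$-2\,u\wedge v$ is $-4$, with multiplicity one, contains the traceless
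symmetric square, of dimension $324$.  The theorem of \cite{T1}, which
is phrased in terms of $\IH^2$, should be read with this in mind.

For singular $X$ we took $\IH^*(X)$ as the definition of the space of
ground states, and (A)--(C) do not depend on that interpretation.  It
would be interesting to know whether $\IH^*(X)$ is always the space of
square-integrable harmonic forms for the singular Ricci-flat metric.
The fermion bilinears of Section~2.2 could then be compared directly
with the operators constructed here.

\end{document}
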